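# Acylindrical hyperbolicity is not a quasi-isometry invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct bi-Lipschitz equivalent finitely generated groups $G$ and $G'$ such that $G$ is acylindrically hyperbolic, while no action of $G'$ on a hyperbolic space has a loxodromic element and $G'$ has no proper subgroup of finite index. This answers a question of Dahmani, Guirardel and Osin. We also show that acylindrical hyperbolicity of countable groups is not a measure equivalence invariant, answering a companion question of Osin.

## 1. Introduction

A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a hyperbolic space. Equivalently, it contains a proper infinite hyperbolically embedded subgroup [Os1, Theorem 1.2].

Dahmani, Guirardel and Osin asked whether this property is a quasi-isometry invariant of finitely generated groups [DGO, Problem 9.1]. Osin repeated the question in his ICM address, together with its analogue for measure equivalence [Os2, Question 2.20]. It is recorded as a longstanding open problem in [DSZ, Appendix], and it is one of the motivations of Margolis and Nguyen's work on extended admissible groups [MN].

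**Previous results.** Positive results are known under additional hypotheses.

- Relative hyperbolicity is a quasi-isometry invariant (Druţu [Dr]).
- Several classes of acylindrically hyperbolic groups are quasi-isometrically rigid, including non-geometric 3-manifold groups (Kapovich–Leeb [KL]) and extended admissible groups [MN].
- Acylindrically hyperbolic groups have Morse elements (Sisto [Si]). This implies invariance among CAT(0) groups; see [Ge1, §6.5].
- Goldsborough, Hagen, Petyt and Sisto [GHPS] proved invariance when the given acylindrically hyperbolic group is a well-behaved hierarchically hyperbolic group. Hughes and Martínez-Pedroza [HM] gave a criterion using quasi-isometries of pairs.

Some groups with Morse elements are neither virtually cyclic nor acylindrically hyperbolic (Olshanskii–Osin–Sapir [OOS], Abbott–Zbinden [AZ]). To our knowledge, none was known to be quasi-isometric to an acylindrically hyperbolic group.

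**New results.** Following [BFG], a group has *property (NL)* if none of its isometric actions on hyperbolic spaces has a loxodromic element.

**Theorem A.** *There are finitely generated groups $G$ and $G'$ such that:*

1. *$G$ and $G'$ are bi-Lipschitz equivalent;*
2. *$G$ is acylindrically hyperbolic;*
3. *$G'$ has property (NL), no unbounded quasimorphism, and no proper subgroup of finite index.*

In particular, $G'$ is not virtually isomorphic to any acylindrically hyperbolic group. So the class of acylindrically hyperbolic groups is not quasi-isometrically rigid, even up to finite index and finite kernels.

**Theorem B.** *There is a countable group that is measure equivalent to a non-abelian free group and in which every element is a commutator. In particular, acylindrical hyperbolicity is not a measure equivalence invariant.*

Theorem A is the main result. Theorem B is independent of it and is a short deduction from work of Gaboriau. We do not settle the quasi-isometry question for finitely presented groups, the measure equivalence question for finitely generated groups, or invariance under finite-index overgroups.

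**Idea of the proof of Theorem A.** The groups are semidirect products $G=K\rtimes Q$ and $G'=K\rtimes Q'$, where $Q$ and $Q'$ lie in a group $P$ acting on $K$. The group $G$ is a small cancellation quotient of a free product $L\rtimes Q=\langle a\rangle*H$.

For $k\in L$, counting the letters $a^{\pm1}$ in $p(k)$ for each $p\in P$ gives a length $\ell(k)$ which is a *function on $P$*. We arrange that $k$ factors accordingly whenever $\ell(k)$ is bounded by a suitable sum of functions.

The key point is a paradoxical decomposition: the constant function $20$ is a sum of pieces which, after translation by elements of $Q'$, sum to at most $18$. So in $G'$ we can cut an element into boundedly many pieces, conjugate them, and reassemble them. This lowers the bound on its length by ten percent, up to an additive constant, but lowers its displacement in a hyperbolic space by only a bounded amount. Hence displacement grows sublinearly. No such decomposition exists for $Q$.

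Transporting a bi-Lipschitz map through a wreath-like product is an idea going back to Dyubina [Dy]; see also [GT]. Our initial map is a shear along a central direction, in the spirit of Gersten's quasi-isometries of central extensions [Ger], which are also used in [MN].

## 2. Actions on hyperbolic spaces

Hyperbolic spaces are geodesic but need not be proper, and actions are isometric. We fix a base point $x$, write $|g|=d(x,gx)$, and abbreviate the Gromov product $(y,y')_x$ to $(y,y')$. The constant $\delta$ satisfies
$$(y,y'')_w\ge\min\{(y,y')_w,(y',y'')_w\}-\delta$$
for all points $y,y',y'',w$.

An element $g$ is loxodromic if and only if $\lim |g^t|/t>0$. An action is of *general type* if it has two loxodromic elements with disjoint pairs of limit points. Such an action has no finite orbit on the boundary.

We use three standard facts; see [CCMT, §3] and [BFG, §2] for the underlying classification of actions.

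**(H1)** If an action has a loxodromic element and is not of general type, then a subgroup of index at most two has a nonzero homogeneous quasimorphism, namely a Busemann quasimorphism.

**(H2)** In an action of general type, a normal subgroup either has bounded orbits or acts with general type. Indeed, otherwise it canonically determines a set of one or two boundary points, which the whole group preserves.

**(H3)** If $K\rtimes Q$ acts, $K$ has bounded orbits and $Q$ contains no loxodromic element, then $K\rtimes Q$ contains none. Indeed, $(kq)^t\in Kq^t$.

Homogeneous quasimorphisms are conjugation invariant, vanish on torsion elements, and restrict to homomorphisms on abelian subgroups. A bounded one is zero. Every quasimorphism is at bounded distance from a homogeneous one.

The next two lemmas are also standard.

**Lemma 2.1.** *Let $r\ge1$ and $C\geq 0$. Suppose that $(x_{i-1},x_{i+1})_{x_i}\le C$ for $0<i<r$, and $d(x_{i-1},x_i)>2C+2\delta$ for $0<i\le r$. Then $x_r\ne x_0$.*

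*Proof.* We show by induction that $(x_0,x_{i+1})_{x_i}\le C+\delta$ for $0<i<r$. This holds for $i=1$. If it holds for $i-1$, then
$$(x_0,x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0,x_i)_{x_{i-1}}>C+\delta .$$
Since $(x_{i-1},x_{i+1})_{x_i}\le C$, hyperbolicity gives the claim for $i$. It follows that $d(x_0,x_{i+1})>d(x_0,x_i)$ for all $i<r$. ∎

**Lemma 2.2.** *If $K$ acts with general type, there are a finite set $E\subset K$ and a constant $C$ such that for all $g,g'\in K$, some $e\in E$ satisfies $|geg'|\ge|g|+|g'|-C$.*

*Proof.* Let $E=\{e_1,e_2,e_3\}$ consist of high powers of three loxodromic elements with pairwise disjoint limit sets. For some $C_0$ we can arrange that, for $i\ne j$,
$$(e_ix,e_jx)\le C_0,\qquad (e_i^{-1}x,e_j^{-1}x)\le C_0,\qquad |e_i|>2C_0+3\delta .$$
At most one $e\in E$ has $(g^{-1}x,ex)>C_0+\delta$, and at most one has $(e^{-1}x,g'x)>C_0+\delta$. Choose $e$ with neither property. Then
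$$(ex,eg'x)=|e|-(e^{-1}x,g'x)>C_0+2\delta,$$
so hyperbolicity gives $(g^{-1}x,eg'x)\le C_0+2\delta$. Therefore $|geg'|\ge |g|+|g'|-|e|-2C_0-4\delta$. ∎

## 3. A paradoxical pair of permutation groups

Suppose $Q\le P\le \operatorname{Sym}(\Omega)$. Write $P_S$ for the pointwise stabilizer of $S\subset\Omega$. Call a function $f$ on $P$ *local* if there is a finite set $S$ such that
$$f(qpu)=f(p)\qquad\text{for all } q\in Q,\ p\in P,\ u\in P_S .$$

**Proposition 3.1.** *There are a countable set $\Omega$, a point $o\in\Omega$, a countable group $P\le\operatorname{Sym}(\Omega)$ and finitely generated subgroups $Q,Q'\le P$ with the following properties.*

**(P1)** *Both $Q$ and $Q'$ act simply transitively on $\Omega$. The bijection $\theta:Q'\to Q$ defined by $\theta(q')o=q'o$ is bi-Lipschitz.*

**(P2)** *$P$ has a central element $z$ all of whose orbits are infinite.*

**(P3)** *$Q'$ has property (NL), no nonzero homogeneous quasimorphism, and no proper subgroup of finite index.*

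**(P4)** *There are local functions $f_1,\dots,f_{30}:P\to\{0,1\}$ and elements $q_1,\dots,q_{30}\in Q'$ such that, for all $p\in P$,*
$$\sum_{i=1}^{30}f_i(p)=20,\qquad \sum_{i=1}^{30}f_i(pq_i)\le 18 .$$

*Proof.* Let $V$ be Thompson's group acting on the Cantor set $\mathfrak C$. It is finitely generated, infinite and simple [CFP]. It has property (NL), and hence no nonzero homogeneous quasimorphism ([Ge2]; see [BFG, Theorem 1.3 and §2.2]).

For each $r$, the group $V$ is transitive on ordered partitions of $\mathfrak C$ into $r$ nonempty clopen sets. This holds because a nonempty clopen set can be cut into any sufficiently large number of cylinders.

**The group $Q$.** Let $N=C(\mathfrak C,\mathbb Z)$, with $V$ acting by $vh=h\circ v^{-1}$. Put
$$Q=(N\oplus N)\rtimes V,\qquad (g,h,v)(g',h',v')=(g+vg',\,h+vh',\,vv').$$
The element $z=(1_{\mathfrak C},0,1)$ is central and has infinite order.

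The indicator functions of proper nonempty clopen sets generate $N$ and form a single $V$-orbit. Hence $Q$ is finitely generated. A $V$-invariant homomorphism from $N$ to an abelian group sends all these indicators to one element $t$. Cutting a set in two gives $t=2t$, so the homomorphism is zero.

It follows that a finite quotient of $Q$, which must kill $V$, is trivial. It also follows that a homogeneous quasimorphism on $Q$ vanishes on $N\oplus N$ as well as on $V$. It is therefore bounded, and so zero.

Suppose $Q$ acts on a hyperbolic space with a loxodromic element. By (H1) the action is of general type. By (H2) the abelian normal subgroup $N\oplus N$ has bounded orbits. Since $V$ has (NL), this contradicts (H3). Thus $Q$ has all the properties listed in (P3).

**Shears.** Let $\Omega=Q$ and $o=1$, and identify $Q$ with its group of left translations. For $m\in\operatorname{Hom}(N,\mathbb Z)$, define a permutation of $\Omega$ by
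$$\sigma_m(g,h,v)=(g+m(h)1_{\mathfrak C},\,h,\,v).$$
Then $\sigma_mo=o$ and $\sigma_m\sigma_{m'}=\sigma_{m+m'}$. For $q=(g,h,v)\in Q$, direct computation gives
$$\sigma_m\,q=z^{m(h)}\,q\,\sigma_{m\circ v}.\tag{3.1}$$

Fix $\xi\in\mathfrak C$ and let $\varepsilon(h)=h(\xi)$. Let $M\le\operatorname{Hom}(N,\mathbb Z)$ be generated by the elements $\varepsilon\circ v-\varepsilon$ with $v\in V$. It is countable and invariant under precomposition with $V$, and $m(1_{\mathfrak C})=0$ for all $m\in M$. By (3.1),
$$P=\{q\sigma_m: q\in Q,\ m\in M\}$$
is a group in which $z$ is central. This proves (P2). The expression $q\sigma_m$ of an element of $P$ is unique.

Put $\sigma=\sigma_\varepsilon$ and $Q'=\sigma Q\sigma^{-1}$. Although $\sigma\notin P$, equation (3.1) gives
$$\sigma q\sigma^{-1}=z^{\varepsilon(h)}\,q\,\sigma_{\varepsilon\circ v-\varepsilon}\in P .$$
So $Q'$ is a simply transitive subgroup of $P$ isomorphic to $Q$. This proves (P3).

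We have $\theta(\sigma q\sigma^{-1})=\sigma(q)$. For $q=(g,h,v)$ and $s=(g_s,h_s,v_s)$,
$$\sigma^{\pm1}(qs)=\sigma^{\pm1}(q)\,s\,z^{\pm h_s(v^{-1}\xi)} .$$
For fixed $s$ the function $h_s$ is bounded. Hence $\sigma$ and $\sigma^{-1}$ are Lipschitz for a word metric on $Q$. This proves (P1).

**The paradox.** For $p=q\sigma_m$ and a clopen set $A$, put $\mu_p(A)=(m+\varepsilon)(1_A)$. This is an integer-valued finitely additive signed measure with $\mu_p(\mathfrak C)=1$.

The function $p\mapsto\mu_p(A)$ is local. It is clearly left $Q$-invariant, and an element of $P$ fixing both $o$ and $(0,1_A,1)$ has the form $\sigma_{m'}$ with $m'(1_A)=0$.

For $v\in V$, put $\hat v=\sigma\,(0,0,v)\,\sigma^{-1}\in Q'$. By (3.1), $p\hat v\in Q\,\sigma_{(m+\varepsilon)\circ v-\varepsilon}$. Therefore
$$\mu_{p\hat v}(A)=\mu_p(vA).\tag{3.2}$$

For disjoint clopen sets $A$ and $D$, let $f_{A,D}(p)=1$ if exactly one of $\mu_p(A)$ and $\mu_p(D)$ is strictly positive, and let $f_{A,D}(p)=0$ otherwise. Fix partitions $\mathfrak C=A_1\sqcup A_2\sqcup A_3=D_1\sqcup\dots\sqcup D_5$ into nonempty clopen sets.

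Among three integers with sum $1$, either one or two are strictly positive. Among five integers of which $r$ are strictly positive, the number of mixed pairs is $r(5-r)\le6$. Hence, everywhere on $P$,
$$\sum_{i<j}f_{A_i,A_j}=2,\qquad \sum_{i<j}f_{D_i,D_j}\le6 .$$

Let $f_1,\dots,f_{30}$ list each of the three functions in the first sum ten times. By (3.2) and transitivity on partitions into three sets, right translation by some $\hat v$ turns any function in the first sum into any prescribed function in the second. Choose $q_i\in Q'$ so that the functions $p\mapsto f_i(pq_i)$ list each of the ten functions in the second sum three times. This proves (P4). ∎

From now on we use only (P1)–(P4).

## 4. A length with values in functions

Let $B=\bigoplus_\Omega\mathbb Z/2$, viewed as the group of finite subsets of $\Omega$ under symmetric difference. Let
$$L_0=F(a_\omega:\omega\in\Omega)*B,\qquad a=a_o,$$
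where $F(\cdot)$ denotes a free group. The group $P$ acts on $L_0$ by automorphisms through its action on $\Omega$.

We use the following observation, which is immediate from presentations. If $Q$ acts on a group $\Lambda$, and acts freely on a set $Z$ with orbit representatives $Z_0$, then
$$(\Lambda*F(Z))\rtimes Q=(\Lambda\rtimes Q)*F(Z_0).\tag{4.1}$$
In particular, $L_0\rtimes Q=\langle a\rangle*H_0$ with $H_0=B\rtimes Q$.

For an element $g$ of a free product $\langle a\rangle*H$, let $\|g\|$ be the sum of the absolute values of the exponents of $a$ in its normal form. This is symmetric, subadditive, and unchanged by multiplication by $H$ on either side. If $\|g\|\le s+t$ with integers $s,t\ge0$, then $g=g'g''$ with $\|g'\|\le s$ and $\|g''\|\le t$.

Let $\mathcal F$ be the set of linear combinations of $1,f_1,\dots,f_{30}$ with nonnegative integer coefficients. It is a countable set of bounded local functions.

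**Proposition 4.1.** *There are a countable group $L\ge L_0$, an action of $P$ on $L$ by automorphisms extending that on $L_0$, and a decomposition*
$$L\rtimes Q=\langle a\rangle*H,\qquad H\ge H_0,$$
*with the following properties. For $k\in L$, define $\ell(k):P\to\mathbb Z_{\ge0}$ by $\ell(k)(p)=\|p(k)\|$.*

**(L1)** *Every $k\in L$ is fixed by $P_S$ for some finite $S$, and $\ell(k)$ is bounded.*

**(L2)** *If $\ell(k)\le f+f'$ with $f,f'\in\mathcal F$, then $k=k_1k_2$ with $k_1,k_2\in L$, $\ell(k_1)\le f$ and $\ell(k_2)\le f'$.*

For any action and decomposition of this form,
$$\ell(kk')\le\ell(k)+\ell(k'),\qquad \ell(p'(k))(p)=\ell(k)(pp').\tag{4.2}$$
Since $Q\le H$, the function $\ell(k)$ is left $Q$-invariant. It is right invariant under the stabilizer of $k$.

*Proof.* The pair $(L_0,H_0)$ satisfies (L1). Suppose that $(L_n,H_n)$ has been constructed and satisfies (L1).

Consider all triples $\tau=(k,f,f')$ with $k\in L_n$, $f,f'\in\mathcal F$ and $\ell(k)\le f+f'$. There are countably many. For each, choose a finite set $S\ni o$ such that $U_\tau=P_S$ fixes $k$ and both $f$ and $f'$ are right $U_\tau$-invariant. Define
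$$L_{n+1}=L_n*F\Big(\bigsqcup_\tau P/U_\tau\Big),$$
with $P$ permuting the new generators by left translation. Let $c_\tau$ be the generator corresponding to the coset $U_\tau$.

The group $Q$ acts freely on $P/U_\tau$, because $pU_\tau\mapsto po$ is an equivariant map to $\Omega$. Let $T_\tau$ be a set of representatives for $Q\backslash P/U_\tau$. By (4.1),
$$L_{n+1}\rtimes Q=(L_n\rtimes Q)*F\big(p(c_\tau):\ \tau,\ p\in T_\tau\big).$$

For $\tau=(k,f,f')$ and $p\in T_\tau$, choose a factorization in $L_n\rtimes Q$:
$$p(k)=g_{\tau,p}\,g'_{\tau,p},\qquad \|g_{\tau,p}\|\le f(p),\qquad \|g'_{\tau,p}\|\le f'(p).$$
Put $s_{\tau,p}=g_{\tau,p}^{-1}\,p(c_\tau)$. The substitution $p(c_\tau)\mapsto s_{\tau,p}$ defines an automorphism of $L_{n+1}\rtimes Q$ fixing $L_n\rtimes Q$ pointwise. Hence
$$L_{n+1}\rtimes Q=\langle a\rangle*H_{n+1},\qquad H_{n+1}=H_n*F(s_{\tau,p}:\ \tau,\ p\in T_\tau).$$
The new function $\|\cdot\|$ extends the old one.

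For $p\in T_\tau$ we have
$$p(c_\tau)=g_{\tau,p}\,s_{\tau,p},\qquad p(c_\tau^{-1}k)=s_{\tau,p}^{-1}\,g'_{\tau,p}.$$
Thus $\ell(c_\tau)\le f$ and $\ell(c_\tau^{-1}k)\le f'$ on $T_\tau$. All four functions are constant on the double cosets $QpU_\tau$, so these inequalities hold on $P$. This is the factorization required for $\tau$.

Each new generator $p(c_\tau)$ is fixed by $P_{pS}$, and has bounded length by (4.2). So (L1) persists. Take $L=\bigcup L_n$ and $H=\bigcup H_n$. ∎

By induction, (L2) extends to finite sums. In particular, $L$ is generated by the set
$$Y=\{y\in L:\ell(y)\le1\}.$$

The next lemma is the only place where (P4) is used.

**Lemma 4.2.** *Let $\lambda:L\to\mathbb R$ be bounded above on $Y$. Suppose there are $C\ge0$ and a finite set $E\subset L$ such that, for all $k,k'\in L$:*

1. *$\lambda(kk')\le\lambda(k)+\lambda(k')+C$;*
2. *$\lambda(q_i(k))\ge\lambda(k)-C$ for $i=1,\dots,30$;*
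3. *$\lambda(kek')\ge\lambda(k)+\lambda(k')-C$ for some $e\in E$.*

*Then $\limsup_{t\to\infty}\lambda(k^t)/t\le0$ for every $k\in L$.*

*Proof.* For integers $t\ge1$, let $\Phi(t)=\sup\{\lambda(k):\ell(k)\le t\}$. We have $\Phi(1)<\infty$ and $\Phi(t)\ge\lambda(1)$. By (L2) and (1),
$$\Phi(s+t)\le\Phi(s)+\Phi(t)+C.$$
Hence $\alpha=\lim\Phi(t)/t$ exists and lies in $[0,\infty)$.

Choose an integer $R$ with $\ell(e)\le R$ for all $e\in E$. Suppose that $\ell(k)\le20t=\sum_i tf_i$. By (L2), we can write $k=k_1\cdots k_{30}$ with $\ell(k_i)\le tf_i$. Applying (3) repeatedly, choose $e_1,\dots,e_{29}\in E$ so that
$$k'=q_1(k_1)\,e_1\,q_2(k_2)\,e_2\cdots e_{29}\,q_{30}(k_{30})$$
satisfies the first inequality below. The other two follow from (2) and (1):
$$\lambda(k')\ \ge\ \sum_i\lambda(q_i(k_i))-29C\ \ge\ \sum_i\lambda(k_i)-59C\ \ge\ \lambda(k)-88C .$$
On the other hand, (4.2) and (P4) give, for all $p\in P$,
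$$\ell(k')(p)\le t\sum_if_i(pq_i)+29R\le18t+29R .$$
Therefore $\Phi(20t)\le\Phi(18t+29R)+88C$. Dividing by $t$ and letting $t\to\infty$ gives $20\alpha\le18\alpha$, so $\alpha=0$.

Finally, $\ell(k^t)\le t\max\ell(k)$ for every $k\in L$, and the conclusion follows. ∎

## 5. The groups $G$ and $G'$

We now express each element of $Y$ as a word of bounded length in $a$ and $B$. The elements of $B$ in these words are chosen so that each of them identifies the relation in which it occurs.

For $\omega\in\Omega$ and $t\ge1$, let
$$I(\omega,t)=\{\omega,z\omega,\dots,z^{t-1}\omega\}.$$
By (P2), this set determines $\omega$ and $t$, and $pI(\omega,t)=I(p\omega,t)$ for $p\in P$.

Enumerate $Y=\{y_1,y_2,\dots\}$. For each $j$, choose a nonempty finite set $S_j\subset\Omega\setminus\{o\}$ such that:

- the points of $S_j\cup\{o\}$ lie in distinct $\langle z\rangle$-orbits;
- $P_{S_j\cup\{o\}}$ fixes $y_j$.

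This is possible by (L1), because an element of $P$ that fixes a point fixes its whole $\langle z\rangle$-orbit pointwise.

Choose positive even integers $t(j,\omega)$, for $j\geq1$ and $\omega\in S_j$, all distinct. Set $n=100$. For $1\le i\le2n$, define
$$b_{j,i}=I(o,i)\cup\bigcup_{\omega\in S_j}I(\omega,t(j,\omega))\ \in B .$$
Write $P_o$ for the stabilizer of $o$.

**Lemma 5.1.** *Suppose that $p,p'\in P_o$ and $p(b_{j,i})=p'(b_{j',i'})$. Then $j=j'$ and $i=i'$. Moreover, $p(y_j)=p'(y_j)$ and $p(b_{j,l})=p'(b_{j,l})$ for all $l$.*

*Proof.* The set $p(b_{j,i})$ meets the $\langle z\rangle$-orbit of $o$ in $i$ points. Its other nonempty intersections with $\langle z\rangle$-orbits are the sets $I(p\omega,t(j,\omega))$. So it determines $i$, $j$ and $p|_{S_j}$. Thus $p^{-1}p'\in P_{S_j\cup\{o\}}$, and this group fixes $y_j$ and every $b_{j,l}$. ∎

Let $K$ be the quotient of $L$ by the normal closure of the $P$-orbits of the elements
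$$
\begin{aligned}
r_j&=y_j^{-1}\,(ab_{j,1})(ab_{j,2})\cdots(ab_{j,n}),\\
r'_j&=(ab_{j,n+1})(ab_{j,n+2})\cdots(ab_{j,2n}),
\end{aligned}
\qquad j\ge1 .
$$
The action of $P$ descends to $K$. Define
$$G=K\rtimes Q,\qquad G'=K\rtimes Q'.$$
We use the same names for elements of $L$ and their images in $K$.

**Proposition 5.2.** *The groups $G$ and $G'$ are finitely generated and bi-Lipschitz equivalent.*

*Proof.* Since $Y$ generates $L$, the relations $r_j=1$ show that $a$ and $B$ generate $K$. Let $b=\{o\}\in B$. As $Q$ is transitive on $\Omega$, the group $G$ is generated by $a$, $b$ and a finite generating set of $Q$. The same holds for $G'$ with $Q'$ in place of $Q$.

Define a bijection $\Psi:G'\to G$ by $\Psi(kq')=k\,\theta(q')$. Since $q'o=\theta(q')o$,
$$\Psi(kq'a)=\Psi(k\,a_{q'o}\,q')=k\,a_{\theta(q')o}\,\theta(q')=\Psi(kq')\,a .$$
Likewise $\Psi(kq'b)=\Psi(kq')\,b$. So $\Psi$ and $\Psi^{-1}$ preserve the Cayley graph edges labelled $a$ or $b$. By (P1), they send the endpoints of every other edge to points at uniformly bounded distance. ∎

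## 6. $G$ is acylindrically hyperbolic

We use two results.

**Small cancellation over free products** [LS, Theorem V.9.3 and Corollary V.9.4]. *Let $\mathcal R$ be a symmetrized subset of a free product satisfying $C'(1/6)$. Then the factors embed in the quotient by $\mathcal R$. The normal form of every nontrivial element of the normal closure of $\mathcal R$ has a subword $s$ such that some $r\in\mathcal R$ has normal form $st$, where $s$ has more syllables than $t$.*

**Hyperbolically embedded subgroups** [DGO, Theorem 4.24]. *Suppose a group has a presentation relative to a subgroup $A$, with a possibly infinite set of further generators, such that the relators have bounded length, only finitely many letters from $A$ occur in them, and there is a linear relative isoperimetric function. Then $A$ is hyperbolically embedded.*

Since $P=QP_o$, the group $G$ is the quotient of $L\rtimes Q=\langle a\rangle*H$ by the normal closure of the elements $p(r_j)$ and $p(r'_j)$ with $p\in P_o$. Such a $p$ fixes $a$ and preserves $B\le H$. So each of these relators has the form
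$$w\,ab_1\,ab_2\cdots ab_n,$$
where the $b_i\in H$ are involutions and $w$ is $p(y_j)^{-1}$ or $1$. By the definition of $Y$, we have $\|w\|\le1$.

This relator is conjugate to
$$\rho=u\,b_2\,a\,b_3\cdots a\,b_{n-2},\qquad\text{where } u=a\,b_{n-1}\,a\,b_n\,w\,a\,b_1\,a .$$
The expression for $u$ contains at most one letter $a^{-1}$. If that letter cancels, it cancels one of the two inner letters $a$, and no further cancellation of letters $a$ is possible. Hence the normal form of $u$ begins and ends with a positive power of $a$. Since $\|u\|\le5$, it has at most four $H$-syllables.

Call $b_2,\dots,b_{n-2}$ the *marked* syllables of $\rho$ and of $\rho^{-1}$. We have shown the following.

- The word $\rho$ is cyclically reduced and has between $194$ and $202$ syllables. Its exponents of $a$ have absolute value at most $5$.
- At most four of its $H$-syllables are unmarked.
- Read cyclically, a marked syllable is followed by a positive power of $a$ in $\rho$, and by a negative power in $\rho^{-1}$.

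Let $\mathcal R$ be the symmetrization of the set of all these words $\rho$. Its elements are the cyclic permutations of the words $\rho^{\pm1}$, possibly with one syllable split between the two ends.

**Lemma 6.1.** *The set $\mathcal R$ satisfies $C'(1/6)$.*

*Proof.* Suppose $r,r'\in\mathcal R$ have the same first $20$ syllables. Nine of the syllables in positions $2,\dots,19$ lie in $H$. At most four of these are unmarked in $r$, and at most four are unmarked in $r'$. So some position in this range is marked in both.

By Lemma 5.1, the syllable in this position determines both the word $\rho$ and its own place in $\rho$. The next syllable determines whether we are reading $\rho$ or $\rho^{-1}$. Let $c$ be the common prefix preceding this position. Then $c^{-1}rc$ and $c^{-1}r'c$ are the same cyclic permutation of the same word, so $r=r'$.

A piece with at least $21$ syllables would give distinct elements of $\mathcal R$ with the same first $20$ syllables. Thus pieces have at most $20<194/6$ syllables. ∎

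**Proposition 6.2.** *The subgroup $\langle a\rangle$ of $G$ is infinite, proper and hyperbolically embedded. In particular, $G$ is acylindrically hyperbolic.*

*Proof.* The subgroup is infinite because the factors embed. It is proper because it lies in $K$.

Present $G$ relative to $\langle a\rangle$, using the elements of $H$ as further generators. As relators take the words $\rho$, together with all words of length at most three in these further generators that are trivial in $H$. These have bounded length and involve only finitely many elements of $\langle a\rangle$.

Consider a nonempty word over $\langle a\rangle\sqcup H$ representing $1$ in $G$. If it is not a normal form, we shorten it by deleting a trivial letter or merging two adjacent letters. If it is a normal form, Lemma 6.1 and the small cancellation theorem let us shorten it by replacing a subword $s$ with $t^{-1}$. Each step uses a bounded number of relators. So the presentation has a linear relative isoperimetric function.

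Now apply [DGO, Theorem 4.24] and [Os1, Theorem 1.2]. ∎

## 7. $G'$ has property (NL)

**Lemma 7.1.** *The group $G'$ has no proper subgroup of finite index.*

*Proof.* By (P3), every finite quotient of $G'$ kills $Q'$. In such a quotient all singletons in $B$ have the same image $\bar b$, and $\bar b^2=1$. Since the integers $t(j,\omega)$ are even, $b_{j,i}$ maps to $\bar b^{\,i}$.

The relations $r_j=1$ now show that the image of $y_j$ is independent of $j$. Since $1\in Y$, this image is trivial. As $Y$ generates $K$, the quotient is trivial. ∎

**Lemma 7.2.** *Every homogeneous quasimorphism $\varphi$ on $G'$ is zero.*

*Proof.* The map $\varphi$ vanishes on the torsion group $B$. So the relations $r_j=1$ show that it is bounded on $Y$.

Apply Lemma 4.2 to the pullbacks of $\varphi$ and $-\varphi$ to $L$, with $E=\{1\}$ and $C$ equal to the defect. Condition (2) holds because $q_i(k)=q_ikq_i^{-1}$ in $G'$. We conclude that $\varphi$ vanishes on $K$.

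It also vanishes on $Q'$ by (P3). Hence it is bounded on $G'=KQ'$, and so it is zero. ∎

**Lemma 7.3.** *If $G'$ acts with general type on a hyperbolic space, then $\sup_{y\in Y}|y|<\infty$.*

*Proof.* By the relations $r_j=1$, it suffices to bound $|b_{j,i}|$ uniformly. Suppose this fails. The element $b_{j,i}b_{j,i'}$ does not depend on $j$. So along a subsequence of indices $j$ we have $|b_{j,i}|\to\infty$ for every $i$.

For $\beta,\beta'\in B$, consider the closed polygon $x,\ \beta x,\ \beta\beta'x,\ \beta'x,\ x$. The Gromov product at each vertex equals $(\beta x,\beta'x)$. By Lemma 2.1,
$$(\beta x,\beta'x)\ge\tfrac12\min\{|\beta|,|\beta'|\}-\delta .$$
Hence there is a boundary point $\eta$ such that $\beta_lx\to\eta$ for *every* sequence $\beta_l\in B$ with $|\beta_l|\to\infty$.

If $g$ normalizes $B$, then $g\beta_lg^{-1}$ is another such sequence, and $g\beta_lg^{-1}x\to g\eta$. Thus $B$ and $Q'$ fix $\eta$. The action is of general type and $G'=\langle a,B,Q'\rangle$, so $a\eta\ne\eta$.

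Now consider the points
$$x_i=(ab_{j,n+1})\cdots(ab_{j,n+i})\,x,\qquad 0\le i\le n .$$
Along our subsequence, the distances $d(x_{i-1},x_i)$ tend to infinity. For $0<i<n$,
$$(x_{i-1},x_{i+1})_{x_i}=\big(b_{j,n+i}\,a^{-1}x,\ \ a\,b_{j,n+i+1}\,x\big).$$
The two points on the right converge to the distinct points $\eta$ and $a\eta$, so these Gromov products stay bounded. For large $j$ in the subsequence, Lemma 2.1 gives $x_n\ne x_0$. This contradicts $r'_j=1$. ∎

**Proof of Theorem A.** By Propositions 5.2 and 6.2 and Lemmas 7.1 and 7.2, it remains to show that $G'$ has (NL).

Suppose $G'$ acts on a hyperbolic space with a loxodromic element. By (H1) and Lemmas 7.1 and 7.2, the action is of general type. By (P3) and (H3), the subgroup $K$ has unbounded orbits. So $K$ acts with general type by (H2).

Let $L$ act through $K$, and put $\lambda(k)=|k|$. We check the hypotheses of Lemma 4.2.

- The function $\lambda$ is bounded on $Y$ by Lemma 7.3.
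- Condition (1) is the triangle inequality.
- Condition (2) follows from $|q_ikq_i^{-1}|\ge|k|-2|q_i|$.
- Condition (3) is Lemma 2.2, after lifting its finite set $E$ to $L$.

Lemma 4.2 gives $\lim|k^t|/t=0$ for every $k\in K$. So $K$ contains no loxodromic element, although it acts with general type. This contradiction completes the proof. ∎

## 8. Measure equivalence

In this section, actions preserve a probability measure on a standard Borel space, and null sets are ignored. We write $\mathcal R_\Lambda$ for the orbit equivalence relation of an action of $\Lambda$.

We write $\mathcal R=\mathcal R_1*\mathcal R_2$ if $\mathcal R_1$ and $\mathcal R_2$ generate $\mathcal R$, and every nonempty path of nontrivial steps alternating between them has distinct endpoints. We use three known results.

**(M1)** The free group $F(x,y)$ has a free action on a space $X$ for which $\mathcal R_{F(x,y)}=\mathcal R_{\langle[x,y]\rangle}*\mathcal S$ for some subrelation $\mathcal S$ (Gaboriau [Ga2, §3]).

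**(M2)** Subrelations of treeable relations are treeable [Ga1, Théorème 5].

**(M3)** A countable group with a free treeable action is measure equivalent to a free group (Hjorth [Hj]; see [Ga2, §2.2]).

Gaboriau used (M1) to construct treeable amalgams. We iterate his construction infinitely often.

**Proof of Theorem B.** Let $\Gamma_0$ be free of rank two. Define
$$\Gamma_{j+1}=\Gamma_j*_{g_j=[x_j,y_j]}\Lambda_j,\qquad \Lambda_j=F(x_j,y_j),$$
where $g_j\in\Gamma_j\setminus\{1\}$. All these groups are torsion-free, so the amalgams are defined. By a diagonal enumeration, choose the $g_j$ so that they exhaust the nontrivial elements of $\Gamma=\bigcup\Gamma_j$.

Every element of $\Gamma$ is a commutator, so every quasimorphism on $\Gamma$ is bounded. Acylindrically hyperbolic groups have unbounded quasimorphisms ([BF]; see [Os2, Theorem 2.19]). Hence $\Gamma$ is not acylindrically hyperbolic.

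For each $j$, co-induce the action (M1) from $\Lambda_j$ to $\Gamma$. Let $Z$ be the product of all these actions and a free action of $\Gamma$. Then $\Gamma$ acts freely on $Z$, and for each $j$ there is a measure-preserving $\Lambda_j$-equivariant map $Z\to X$. This map is bijective on $\Lambda_j$-orbits. Pulling back (M1) gives, on $Z$,
$$\mathcal R_{\Lambda_j}=\mathcal R_{\langle g_j\rangle}*\mathcal S_j .\tag{8.1}$$
Each $\mathcal S_j$ is treeable by (M2).

We claim that $\mathcal R_{\Gamma_{j+1}}=\mathcal R_{\Gamma_j}*\mathcal S_j$. Generation is clear. Suppose there is a closed alternating path, and take a shortest one, which alternates cyclically. By (8.1), some of its $\mathcal R_{\Gamma_j}$-steps lie outside $\mathcal R_{\langle g_j\rangle}$.

Each segment between consecutive such steps alternates between $\mathcal S_j$ and $\mathcal R_{\langle g_j\rangle}$, beginning and ending with $\mathcal S_j$. By (8.1), its endpoints differ by an element of $\Lambda_j\setminus\langle g_j\rangle$. Since the action is free, we obtain a nonempty reduced word in the amalgam $\Gamma_{j+1}$ that represents $1$. This is impossible, and the claim follows.

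Consequently, the union of a treeing of $\mathcal R_{\Gamma_0}$ and treeings of all the $\mathcal S_j$ is a treeing of $\mathcal R_\Gamma$. By (M3), $\Gamma$ is measure equivalent to a free group. That free group is non-abelian because $\Gamma$ is non-amenable, and so it is acylindrically hyperbolic. ∎
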